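\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{que}{Question}[section]

\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\K{\mathbf{K}}
\def\bbP{\mathbb{P}}
\def\N{{\mathsf{N}}}
\def\dd{{\mathsf{d}}}
\def\ee{{\mathsf{e}}}
\def\Id{{\mathsf{Id}}}
\def\Aut{{\mathsf{Aut}}}
\def\NS{{\mathrm{NS}}}
\def\Pic{{\mathrm{Pic}}}
\def\Sep{{\mathrm{Sep}}}
\def\Sym{{\mathrm{Sym}}}
\def\vol{{\mathrm{Vol}}}
\def\mult{{\mathrm{mult}}}
\def\htop{{\mathrm{h_{top}}}}
\def\hpol{{\mathrm{h_{pol}}}}
\def\hmean{{\overline{\mathrm{h}}_{\mathrm{pol}}}}
\numberwithin{equation}{section}

\begin{document}

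\title[A Gromov--Yomdin formula for slow dynamics]{A Gromov--Yomdin formula for automorphisms with slow dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a zero entropy automorphism of a compact K\"ahler manifold of dimension $k$, whose iterated graphs have volume of order $n^{k+\dd}$. Cantat and Paris-Romaskevich bounded its polynomial entropy by $k+\dd$. We show that the term $k$ disappears if orbits are required to be apart during a positive proportion of the time. On projective manifolds, we prove that the resulting bound $n^{\dd}$ is exact for every $f$. In particular $\dd\leq \hpol(f)\leq \dd+k$. This answers two of their questions in the projective case.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Orbits and volumes}
Let $f$ be an automorphism of a compact K\"ahler manifold $(X,\kappa)$ of dimension $k$. For $1\leq m\leq n$, let $\Sep_\varepsilon(n,m)$ be the largest size of a set in which any two distinct points satisfy $dist(f^j(x),f^j(y))>\varepsilon$ for at least $m$ of the times $0\leq j<n$. The {\bf polynomial entropy} is
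\[
\hpol(f)=\lim_{\varepsilon\to 0}\limsup_{n\to\infty}\frac{\log \Sep_\varepsilon(n,1)}{\log n}.
\]
It counts points that are separated for the distance $\max_{j<n}dist(f^j(x),f^j(y))$. Replacing the maximum by the average, one gets the {\bf mean polynomial entropy} $\hmean(f)\leq \hpol(f)$, a topological version of the slow entropy of Katok and Thouvenot \cite{KT}.

The volume of the $n$-th iterated graph is
\[
\vol(n)=\int_X\Big(\sum_{j=0}^{n-1}(f^j)^*\kappa\Big)^k .
\]
If $\htop(f)=0$, then $\vol(n)\asymp n^{k+\dd(f)}$ for an even integer $\dd(f)\geq 0$, which is determined by the action of $f$ on cohomology \cite{LOZ}.

\subsection{Earlier results}
Let $s_j(f)$ be the polynomial growth rate of $(f^n)^*$ on $H^{j,j}(X)$, and $s(f)=\sum_j s_j(f)$. Cantat and Paris-Romaskevich obtain their main theorem \cite[Theorem~2.1]{CPR} from the inequality
\begin{equation}\label{eq:CPR}
\hpol(f)\leq k+\dd(f),
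\end{equation}
which follows from Gromov's argument \cite{Gromov}, and from the estimates $\dd(f)\leq s(f)$ and $\dd(f)\leq ks_1(f)$. These estimates were improved by Lin, Oguiso and Zhang \cite{LOZ}, and then by Hu and Jiang \cite{HJ1,HJ2}, who proved
\begin{equation}\label{eq:HJ}
\tfrac14\, s_1(f)(s_1(f)+2)\leq \dd(f)\leq \tfrac12\, ks_1(f)\leq k(k-1),
\end{equation}
the first inequality being stated for projective varieties. See also \cite{HJ3}, and \cite{Hu} for meromorphic maps.

All these improvements concern the number $\dd(f)$. We are concerned with the comparison \eqref{eq:CPR} between orbits and volumes. No converse to it was available, because the error terms in Yomdin's theorem \cite{Yomdin} are too large. In \cite{CPR} it is left open whether $\hpol(f)>0$ when $f^*$ has infinite order (\S 2.3), and whether $\hpol(f)<1$ forces $f$ to lie in a compact group (Question~8.1).

\subsection{Results}
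The first theorem improves Gromov's estimate, which is the case $m=1$, by a factor $m^k$.

\begin{thmA}
There is a constant $C=C(X,\kappa)$ such that every automorphism of $X$ satisfies
\[
\Sep_\varepsilon(n,m)\leq C\,\varepsilon^{-2k}\,m^{-k}\,\vol(n)
\]
for all $1\leq m\leq n$ and $0<\varepsilon\leq 1$.
\end{thmA}

The second theorem, which takes most of the paper, is the converse.

\begin{thmB}
Let $f$ be an automorphism of a complex projective manifold with $\htop(f)=0$. There are $\varepsilon,c>0$ such that
$\Sep_\varepsilon(n,\lceil n/2\rceil)\geq c\,n^{\dd(f)}$ for all $n\geq 1$.
\end{thmB}

\begin{corC}
Let $f$ be an automorphism of a compact K\"ahler manifold $X$ of dimension $k$, with $\htop(f)=0$. Then
\[
\hmean(f)\leq \dd(f)\leq \min\{s(f),\,k(k-1)\}.
\]
If $X$ is projective, then
\[
\hmean(f)=\dd(f)\qquad\text{and}\qquad \dd(f)\leq \hpol(f)\leq \dd(f)+k .
\]
In that case $\hpol(f)\geq 2$ if $f^*$ has infinite order, and $\hpol(f)<1$ if and only if $f$ lies in a compact subgroup of $\Aut(X)$.
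\end{corC}

Both ends of the interval are attained in every dimension. On tori $\hpol(f)=\dd(f)$, and this number can be $k(k-1)$ (see \cite[\S 4.3]{CPR} and \cite[Theorem~1.4]{LOZ}). A product of $k$ loxodromic homographies has $\dd(f)=0$ and $\Sep_\varepsilon(n,m)\asymp (n/m)^k$, so the exponent of $m$ in Theorem~A is optimal too. Our proof of Theorem~B is algebraic, and we do not settle the following.

\begin{que}
Does Theorem~B hold on all compact K\"ahler manifolds?
\end{que}

\subsection{Method}
Theorem~A comes from a Monge--Amp\`ere mass estimate. For Theorem~B, we show that the growth of $\vol(n)$ is produced by a family of abelian varieties, where orbits can be counted. For surfaces, such a family is given by Gizatullin's theorem \cite{Giz}.

Part~II borrows several ideas. Small Seshadri constants produce fibrations, as in \cite{ELK,HK}. Lemma~\ref{lem:orbit} is modelled on Philippon's zero estimate \cite{Phi}, and the determinant of \S\ref{par:translation} on the interpolation determinants of transcendence theory. Section~\ref{sec:wronskian} uses a torus bundle over the square of a variety, and a determinant that vanishes too much along the diagonal. We seem to recall this device from recent work on the non-vanishing conjecture; we cannot give a reference, and do not claim it as ours.

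\medskip
\begin{center}
{\bf Part I.-- The upper bound}
\end{center}

\section{Proof of Theorem A}

By cutting off a logarithm in local coordinates, one finds $c=c(X,\kappa)>0$ and, for every $a\in X$, a function $\chi_a\leq 0$ such that
\begin{itemize}
\item $\kappa+dd^c\chi_a\geq 0$, and $\chi_a$ is supported in the ball $B(a,\varepsilon/2)$;
\item $\chi_a$ is smooth outside $a$, and its Lelong number at $a$ is $c\varepsilon^2$.
\end{itemize}
Set $\Omega=\sum_{j<n}(f^j)^*\kappa$ and $m'=\lceil m/2\rceil$. For $x\in X$, define
\[
\varphi_x=\max_{J}\ \sum_{j\in J}\chi_{f^j(x)}\circ f^j,
\]
where $J$ runs over the subsets of $\{0,\ldots,n-1\}$ with $m'$ elements. Each sum is $\Omega$-plurisubharmonic, hence so is $\varphi_x$. This function is locally bounded outside $x$, and its Lelong number at $x$ is $c\varepsilon^2m'$. It vanishes near $y$ as soon as $dist(f^j(x),f^j(y))>\varepsilon/2$ for $m'$ values of $j$.

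Let $S$ be a set realizing $\Sep_\varepsilon(n,m)$. Since $2(m'-1)<m$, the functions $\varphi_x$, $x\in S$, have disjoint supports. So $\varphi=\sum_{x\in S}\varphi_x$ is $\Omega$-plurisubharmonic, with finitely many poles. By \cite{Dem}, $(\Omega+dd^c\varphi)^k$ is a positive measure of total mass $\int_X\Omega^k$, and its mass at a pole is at least the $k$-th power of the Lelong number. Thus $|S|\,(c\varepsilon^2m')^k\leq \vol(n)$. \qed

\medskip
\begin{center}
{\bf Part II.-- Automorphisms without first integral}
\end{center}

\section{Invariant fibrations}

A {\bf first integral} is a non-constant rational function which is fixed by some positive iterate of $f$. We write $q(X)=h^1(X,\mathcal O_X)$. Part~II is devoted to the following theorem, whose terms are defined in \S\ref{par:systems}.

\begin{thm}\label{thm:structure}
Let $f$ be an automorphism of a complex projective manifold $X$, with $\htop(f)=0$ and no first integral. Assume that $q(X')=q(X)$ for every cover $X'$ of $X$. Then the fiber of the Albanese morphism of $X$ is bounded, and its irregularity is zero.
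\end{thm}

\subsection{Systems}\label{par:systems}
We must consider generic fibers over bases on which $f$ acts non-trivially. So we call {\bf system} a projective manifold $V$ over a field $\K$ isomorphic to $\C$, with an automorphism $f$ of the scheme $V$ which is virtually unipotent on $\NS(V)$. Here $f$ may act non-trivially on $\K$, and $\NS$ has rational coefficients. We freely replace $f$ by positive iterates, and {\bf invariant} means invariant under one of them.

Let $\N$ be the logarithm of $f^*$. It is a derivation of the intersection ring, it commutes with equivariant pull-backs and push-forwards, and its kernel is the space of invariant classes. We write $\gamma\leq\gamma'$ if $\gamma'-\gamma$ is pseudo-effective. Classes on different birational models are compared on a common model, and $\gamma\boxplus\gamma'$ is the sum of the pull-backs to a product.

If $L$ is ample, then $L(j):=\exp(j\N)L$ is ample for all $j\in\Z$. Hence the last non-zero class $\N^iL$ is nef, and its index $i=2r(V)$ is even and independent of $L$. We say that $V$ is {\bf bounded} if $r(V)=0$, that is, if $\N=0$ on $\NS(V)$. This holds as soon as $\N^2L=0$, or some big class is invariant.

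A {\bf cover} of $V$ is a system with an equivariant, surjective and generically finite morphism to $V$. Any finite extension of $\K(V)$ to which an iterate of $f$ extends gives a cover, by normalization and functorial resolution \cite{Kol}. Virtual unipotence is inherited, because the pull-back of $L$ is big and its orbit grows polynomially.

A {\bf fibration} of $V$ is a subfield containing $\K$ and algebraically closed in $\K(V)$. If it is invariant, it is realized by a morphism of systems $\widetilde V\to T$, where $\widetilde V$ is a birational cover of $V$. Indeed, $f$ acts on the closure of the set of general fibers in the Hilbert scheme, and one resolves this closure and the graph functorially. The {\bf fiber} means the geometric generic fiber. It is a system, once $f$ is extended to an algebraic closure of $\K(V)$. An invariant fibration of the fiber has a smallest field of definition, finite over $\K(T)$ and invariant; so it comes from an invariant fibration of a cover of $V$. A system of positive dimension is {\bf primitive} if its only invariant fibrations are the two trivial ones.

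\begin{lem}\label{lem:vertical}
Let $\pi\colon V\to T$ be a surjective morphism of systems with connected fibers, whose fiber $F$ satisfies $q(F)=0$.
\begin{enumerate}
\item A class of $\NS(V)$ that vanishes on $F$ is of the form $\pi^*\eta+E$, where $E$ is a combination of invariant vertical prime divisors. If $\pi$ is smooth, one can take $E=0$.
\item If $F$ is bounded, every ample class can be written $L=L_0+\pi^*\zeta$ with $\N^2L_0=0$, and even $\N L_0=0$ if $\pi$ is smooth. In particular, $V$ is bounded if $F$ and $T$ are.
\end{enumerate}
\end{lem}

\begin{proof}
A numerically trivial line bundle on $F$ is torsion, so the class in (1) is that of a vertical divisor. Over the open set where $\pi$ is smooth, this divisor is a pull-back. The remaining vertical prime divisors are finite in number, and $f$ permutes them.

For (2), write $\N L=\pi^*\eta+E$, $d=\dim F$, and $\zeta=\pi_*(L^{d+1})/((d+1)L^d\cdot F)$. Then $\N\zeta=\eta+\pi_*(E\cdot L^d)/(L^d\cdot F)$. The last term is supported on the image of $E$, so it is invariant.
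\end{proof}

\subsection{The Albanese morphism}
Say that $X$ is {\bf maximal} if all its covers have the same irregularity as $X$. Their Albanese varieties are then isogenous. Recall that the Zariski closure of a very general orbit is a fiber of the map defined by the invariant rational functions \cite[Th\'eor\`eme~4.1]{AC}.

\begin{lem}\label{lem:albanese}
Let $f$ be an automorphism of a complex projective manifold $X$, with $\htop(f)=0$ and no first integral. Let $p\colon X\to A$ be the Albanese morphism.
\begin{enumerate}
\item Every orbit in $A$ is Zariski dense, and $p$ is smooth and surjective with connected fibers. In particular $q(X)\leq\dim X$, so that $X$ has a maximal cover.
\item If $X$ is maximal and $p$ factors through an equivariant morphism $\pi\colon X\to Y$ which is surjective with connected fibers, then the fiber $F$ of $\pi$ has $q(F)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
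On $A$ we have $f(z)=u(z)+\sigma$ with $u$ unipotent. The class of $\sigma$ generates a dense subgroup of $A/(u-\Id)A$, since otherwise an iterate of $f$ would act trivially on a non-zero quotient of $A$. By \cite[Theorem~7.2]{RRZ}, this implies that $A$ has no proper non-empty invariant closed subset. Apply this to the image of $p$ and to its set of critical values. The Stein factorization of $p$ is then \'etale over $A$, hence trivial.

In (2), the abelian varieties $\Pic^0(X_y)$ are isomorphic along a Zariski dense orbit of $Y$. An abelian variety has finitely many polarizations of given degree up to isomorphism \cite{NN}. So the moduli map of the polarized family $\Pic^0(X_y)$ is constant, and the monodromy on $H^1(X_y;\Z)$ is finite. Its kernel is invariant under $f$, and defines a cover $X'$ of $X$. By the invariant cycle theorem \cite{Del}, $H^1(X';\Q)$ surjects onto $H^1(X_y;\Q)$. Thus $q(X')\geq \dim A+q(F)$.
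\end{proof}

\subsection{Exceptional systems}
A nef class $M$ is {\bf generically positive} if it has positive degree on every curve through a very general point. If it is not, its nef reduction \cite{BCE} is a canonical fibration, with fibers of positive dimension on which $M$ is numerically trivial.

A system $F$ is {\bf exceptional} if it is primitive, not bounded, and $q(F)=0$.

\begin{lem}\label{lem:exceptional}
Let $F$ be exceptional.
\begin{enumerate}
\item A line bundle whose class is invariant has $h^0\leq 1$.
\item Every non-zero invariant nef class is generically positive.
\item Let $F_1$ and $F_2$ be systems over the same field, obtained from $F$ by extending scalars. If an invariant fibration of $F_1\times F_2$ has fibers of positive dimension, they contain the fibers of one of the two projections.
\end{enumerate}
\end{lem}

\begin{proof}
If $h^0\geq 2$, the Iitaka fibration is non-constant, and it is invariant because $q(F)=0$. So the bundle is big and $F$ is bounded, a contradiction. Assertion (2) follows in the same way from the nef reduction. Both assertions survive extensions of scalars.

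Let $V$ be $F_1$, $F_2$ or $F_1\times F_2$, and let $\phi\colon\widetilde V\to T$ be an invariant fibration with $\dim T>0$. By (1) and the K\"unneth formula, $T$ is not bounded. Take $H$ ample on $T$. The class $\phi^*\N^{2r(T)}H$ is nef, invariant and non-zero. It comes from $V$, because $\N$ kills the exceptional divisors of $\widetilde V\to V$, and it vanishes on the fibers of $\phi$. If $V=F_i$, then (2) shows that these fibers are points, so $F_i$ is primitive. If $V=F_1\times F_2$, the class is $M_1\boxplus M_2$ with, say, $M_1\neq 0$. By (2), the fibers of $\phi$ lie in those of the first projection, which are primitive by the previous case.
\end{proof}

\section{Seshadri constants, slopes and minimal models}

From now on, $m$ denotes a large and divisible integer, which is chosen last. Ample classes are represented by $\Q$-divisors.

\subsection{Seshadri constants}
For an ample class $\alpha$, let $\ee(\alpha)=\inf_\Gamma \alpha\cdot\Gamma/\mult_x\Gamma$ be the Seshadri constant at a very general point $x$. Every subvariety $W$ of dimension $w$ satisfies $\alpha^w\cdot W\geq \ee(\alpha)^w\,\mult_xW$. If $\tau<\ee(\alpha)$, then $m\alpha$ generates the jets of order $m\tau$ at $x$. The same holds for several points, with sums of multiplicities; see \cite[\S 5.1]{Laz}. We also use the differentiation lemma of \cite[\S 2]{ELK}:

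\smallskip
\noindent(D) {\sl Let $U$ be a smooth affine variety with \'etale coordinates, and let $\varphi$ be a section on $U\times W$ of a line bundle pulled back from $W$. Let $R\subset U\times W$ be irreducible and dominate $W$. If the derivatives of $\varphi$ of order $\leq e$ in the variables of $U$ vanish on $R$, then $\mult_R\varphi>e$.}

\begin{lem}\label{lem:gap}
Let $\beta$ be an ample class on a projective manifold $Z$ of dimension $z$, and let $C\geq 1$. There is a fibration of $Z$ whose general fiber $W$ has dimension $w>0$ and satisfies
\[
\beta^w\cdot W\leq (2zC^z\,\ee(\beta))^w,
\]
and which is preserved by every birational map $g$ of $Z$, $\K$-linear or not, such that $g^*\beta\leq C\beta$.
\end{lem}

\begin{proof}
Let $t>\ee(\beta)$. A {\bf $t$-family} is an irreducible family of pointed curves $(\Gamma,y)$ with $\beta\cdot\Gamma\leq t\,\mult_y\Gamma$, whose marked points dominate $Z$. Such families exist. Let $\mathbf L_t$ be the field of functions that are constant on the general curve of every $t$-family. It is a fibration, with fibers $W$ of dimension $w>0$. We claim that $\beta^w\cdot W\leq (zt)^w$.

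Let $R_0\subset Z\times Z$ be the diagonal. Given $R_i$ and a $t$-family, let $R_{i+1}\supset R_i$ be an irreducible variety swept out by curves $\{x\}\times\Gamma$, where $(x,y)\in R_i$ is general and $(\Gamma,y)$ is in the family. Go on as long as the dimension can be increased, up to $R=R_l$ with $l\leq z$. For general $(x,y)\in R$, the slice $R_x$ contains the curves marked at $y$. By induction on $i$ it contains the slices $(R_i)_y$, hence $R_y$. Each component of $R_y$ contains $y$ and has the dimension of $R_x$, while $y$ lies on a single component of $R_x$. So the general slices are irreducible, $R_x=R_y$, and these slices are the fibers $W$.

Fix a general $W$ and restrict the $R_i$ to $W\times W$. If the claim fails, a count of dimensions gives a family of non-zero sections $\varphi(x,\cdot)\in H^0(W,m\beta)$, for $x$ in an open set, of multiplicity $>z\lceil mt\rceil$ along $R_0$. A derivative of $\varphi$ in $x$ whose multiplicity along $R_i$ exceeds $mt$ vanishes on the curves $\{x\}\times\Gamma$, hence on $R_{i+1}$. By (D) and induction, $\mult_{R_i}\varphi>(z-i)\lceil mt\rceil$. So $\varphi$ vanishes on $R_l=W\times W$, which is absurd.

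The fields $\mathbf L_t$ decrease with $t$. Thus $\mathbf L_t=\mathbf L_{Ct}$ for some $t=2C^i\ee(\beta)$ with $i<z$. A map $g$ as in the statement sends $t$-families to $Ct$-families, so $g^*\mathbf L_t\subset \mathbf L_t$. These two fibrations have the same transcendence degree, so they are equal.
\end{proof}

\begin{lem}\label{lem:orbit}
Given $w$ and $C\geq 1$, there are $c>0$ and $n_0$ with the following property. Let $g$ be an automorphism of a complex projective variety $W$ of dimension $w$, whose very general orbits are Zariski dense. Let $n\geq n_0$, and let $\alpha$ be an ample class such that $\alpha^w\leq C$, $\ee(\alpha)\geq 1/C$, and $3\alpha-(g^j)^*\alpha$ is nef for $0\leq j\leq wn$. Then, for $x$ very general, every curve $\Gamma$ satisfies
\[
\alpha\cdot\Gamma\geq c\,n^{-1/w}\sum_{l=0}^{n-1}\mult_{g^l(x)}\Gamma .
\]
\end{lem}

\begin{proof}
Choose a rational number $t\leq 1$ between $2cn^{-1/w}$ and $3cn^{-1/w}$. If $c$ is small, there is a family of non-zero sections $\varphi(x,\cdot)\in H^0(W,m\alpha)$, for $x$ in an open set $U$, of multiplicity $\geq (w+2)mt$ at the points $g^j(x)$, $0\leq j<(w+1)n$. For $0\leq i\leq w$, let $Z_i\subset U\times W$ be defined by the equations $(\partial\varphi)(x,g^j(y))=0$, where $0\leq j\leq in$ and $\partial$ is a derivative in $x$ of order $\leq imt$.

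These equations have multiplicity $\geq 2mt$ at $y=g^l(x)$ for $0\leq l<n$, and degree $\leq 3m\,\alpha\cdot\Gamma$ on a curve $\Gamma$. If the conclusion fails, they all vanish on a family of curves $\{x\}\times\Gamma$ meeting the graph of some $g^l$. Let $d_i$ be the largest dimension of a component of $Z_i$ that dominates both factors. Then $2w>d_0\geq\dots\geq d_w>w$, so $d_i=d_{i+1}$ for some $i$.

Let $R$ be such a component of $Z_{i+1}$, of dimension $d_i$. The varieties $(\Id\times g^j)(R)$, $0\leq j<n$, are components of $Z_i$. They are distinct, because very general orbits are dense. By (D), the equations of $Z_i$ have multiplicity $>mt$ along them. Fix a very general $x$, and multiply the equations by sections without common zero to make them sections of $4m\alpha$. The $n$ slices have codimension $e\leq w-1$ in $W$, and degree $\geq C^{-w}$. B\'ezout's inequality gives $n(mt)^eC^{-w}\leq (4m)^e\alpha^w$. So $nt^{w-1}$ is bounded, which is false for large $n$.
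\end{proof}

\subsection{Slopes}
On a manifold of dimension $v$ with an ample class $\alpha$, degrees and slopes are computed with $\alpha^{v-1}$.

\begin{lem}\label{lem:slopes}
\begin{enumerate}
\item If $M$ is a nef and generically positive line bundle, then $\mu_{\max}(T_V)\leq 2v\,M\cdot\alpha^{v-1}$.
\item Let $\mathcal E$ be a reflexive sheaf of rank $e$, and $\gamma$ a $\Q$-divisor, such that $\mu_{\max}(\mathcal E)$ and $\gamma\cdot\alpha^{v-1}$ are at most $C\alpha^v$. For $0<S\leq 1$ and large $m$,
\[
\sum_{i<mS}h^0\big(V,(\Sym^i\mathcal E)^{**}\otimes\mathcal O(m\gamma)\big)\leq C'(mS)^e\,m^v\alpha^v,
\]
where $C'$ depends only on $C$, $e$ and $v$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that the maximal destabilizing subsheaf $\mathcal F\subset T_V$ has positive degree. By Miyaoka's theorem \cite{SB}, for every ample class $H$, a general point lies on a rational curve $\Gamma$ with $H\cdot\Gamma\leq 2v\,H\cdot\alpha^{v-1}/\deg\mathcal F$. Since $M\cdot\Gamma\geq 1$, we get (1) by taking $H=M+\eta\alpha$ with $\eta\to 0$.

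For (2), let $\Gamma$ be a general complete intersection of $v-1$ divisors of $|l\alpha|$, with $l$ so large that the Mehta--Ramanathan theorem applies to $\mathcal E$. Each sheaf $\mathcal G$ in the sum has maximal slope $\leq 2Cml^{v-1}\alpha^v$ on $\Gamma$. Filtering its sections by their order along $\Gamma$, we get
\[
h^0(V,\mathcal G)\leq\sum_{a\in\Z_{\geq 0}^{v-1}}h^0(\Gamma,\mathcal G(-|a|l\alpha)).
\]
The terms with $|a|>2Cm/l$ vanish, and the others are at most $\mathrm{rk}(\mathcal G)(2Cml^{v-1}\alpha^v+1)$. The estimate follows.
\end{proof}

\subsection{Minimal models}

\begin{lem}\label{lem:mmp}
Let $X\to Y$ be a surjective morphism of projective manifolds with connected fibers, and let $F$ be its fiber. Let $M$ be a line bundle, nef over $Y$ and generically positive on $F$. Let $t>2\dim X$, and let $H$ be an ample class. Then $K_X+tM$ is pseudo-effective on $F$, and $K_X+tM+H$ has a minimal model $X^+$ over $Y$, obtained by contracting or flipping $M$-trivial rays. The line bundle $M$ descends to $X^+$.
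\end{lem}

\begin{proof}
Write $H\sim_\Q\Delta$ with $(X,\Delta)$ klt, and run the minimal model program with scaling, which terminates by \cite{BCHM}. At each step, the ray is $(K+\Delta)$-negative, hence spanned by a curve $\Gamma$ with $-(K+\Delta)\cdot\Gamma\leq 2\dim X$ \cite{Kaw}. So $M\cdot\Gamma=0$, and $M$ descends to a relatively nef line bundle on the next model. The program cannot end with a Mori fiber space, whose fibers would be $M$-trivial. Since $H$ is arbitrary, $K_X+tM$ is pseudo-effective on $F$.
\end{proof}

\section{A Wronskian}\label{sec:wronskian}

Let $V\to Y$ be a surjective morphism of systems with connected fibers. Assume that $Y$ is bounded (it may be a point), that the fiber $F$ is exceptional, and that $r(V)=r(F)=r$. Let $L$ be an ample line bundle which is killed in $\Pic(V)$ by a power of $f^*-\Id$. Set
\[
v=\dim V,\qquad M=\N^{2r}L,\qquad M'=\N^{2r-1}L .
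\]
An ample class $\alpha$ on a smooth birational model $V'\to V$ is {\bf $C$-adapted} if
\begin{enumerate}
\item[(a)] $f^*\alpha\leq C\alpha$;
\item[(b)] $K_{V'}\cdot\alpha^{v-1}\leq C\alpha^v$;
\item[(c)] there is a class $\gamma\leq C\alpha$ on $V'$ such that $\gamma\pm M'$ and $\gamma-M$ are nef.
\end{enumerate}

\begin{pro}\label{pro:wronskian}
Assume that $M$ is generically positive. For every $C$ there is $c>0$ such that every $C$-adapted class with $\alpha^v\leq C\,\ee(\alpha)^v$ satisfies $\alpha^v\geq c$.
\end{pro}

\begin{proof}
Write $\alpha^v=\delta^v$, and suppose that $\delta$ is very small. Below, the symbols $\lesssim$ and $\gtrsim$ hide constants that do not depend on $\alpha$.

Set $L_i=(f^*-\Id)^{2r-2+i}L\in\Pic(V)$ for $1\leq i\leq\rho$, where $L_{\rho+1}$ is trivial. Numerically, the $L_i$ are combinations of $M'$ and $M$, and $L_2\equiv M$. Let $Z^0\to V'\times V'$ be the torsor under $\mathbb G=\mathbb G_m^\rho$ defined by the line bundles $L_i\boxtimes L_i^{-1}$. Let $Z$ be the associated $(\bbP^1)^\rho$-bundle, $\partial=Z\setminus Z^0$, and $z=2v+\rho$ its dimension. After multiplying $\gamma$ by a constant, $\gamma+\sum a_iL_i$ is nef for all $|a_i|\leq 1$. Then $\gamma\boxplus\gamma+\partial$ is nef and relatively ample, so
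\[
\beta=(\alpha+\gamma)\boxplus(\alpha+\gamma)+\partial
\]
is ample. The map $f\times f$ lifts birationally to $Z$ by $(w_i)\mapsto(w_iw_{i+1})$, and $f^*\partial\leq 2\partial$. Hence $f^*\beta\lesssim\beta$.

\smallskip
{\sl Step 1.-- We have $\ee(\beta)\lesssim\delta$.} Suppose that $\ee(\beta)>\tau=\lambda\delta$, where $\lambda$ is a large constant. Choose $J=\binom{m\tau+z}{z}$ sections of $m\beta$ which are eigenvectors of $\mathbb G$, and whose jets of order $m\tau$ at some point of $Z^0$ are independent. The determinant of their jets is a non-zero section on $Z^0$ of $J(m\beta+\frac{m\tau}{z+1}K_{Z^0})$. It is again an eigenvector, with weights $|a_i|\leq Jm$. So it is the product of a monomial in the $w_i$ and a section $\Delta$ of $\gamma_+\boxplus\gamma_-$ on $V'\times V'$, where
\[
\gamma_\pm=Jm(\alpha+\gamma)\pm\sum a_iL_i+\tfrac{Jm\tau}{z+1}K_{V'} .
\]
By (b) and (c), $\gamma_-\cdot\alpha^{v-1}\lesssim Jm\delta^v$. Restricting $\Delta$ to $\{x\}\times V'$, and using $\ee(\alpha)\gtrsim\delta$, we see that its multiplicity along the diagonal is $\lesssim Jm\delta$.

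The diagonal lifts to a submanifold $\Sigma\simeq V'$ of $Z^0$. Its conormal bundle has rank $v+\rho$, and is an extension of $\mathcal O^\rho$ by $\Omega_{V'}$. By Lemma~\ref{lem:slopes}(1), (b) and (c), the maximal slope of this bundle is $\lesssim\delta^v$. By Lemma~\ref{lem:slopes}(2), vanishing to order $mS$ along $\Sigma$ imposes $\lesssim m^zS^{v+\rho}\delta^v$ conditions on a section of $m\beta$, provided $S\leq 1$. This is at most $J/2$ for $S=c_1\lambda^{z/(v+\rho)}\delta$, with a small constant $c_1$.

After a change of basis, half of the columns of the determinant vanish to order $m(S-\tau)$ along $\Sigma$. Thus $Jm(S-\tau)/2\lesssim Jm\delta$, that is, $c_1\lambda^{z/(v+\rho)}-\lambda\lesssim 1$. Since $z>v+\rho$, this is false for large $\lambda$.

\smallskip
{\sl Step 2.-- A fibration of $V\times V$.} By Lemma~\ref{lem:gap}, $Z$ has a fibration, invariant under $f$ and $\mathbb G$, whose fibers $W$ satisfy $\beta^w\cdot W\lesssim\delta^w$ with $w=\dim W>0$. Let $\overline W$ be the image of $W$ in $V'\times V'$, and $w'$ its dimension. Since $\beta$ is integral on the fibers of $Z\to V'\times V'$,
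\[
\beta^w\cdot W\geq\beta^{w-w'}\cdot(\alpha\boxplus\alpha)^{w'}\cdot W\geq\ee(\alpha)^{w'}\gtrsim\delta^{w'} .
\]
So $w'=w$. By $\mathbb G$-invariance, the $\overline W$ are the fibers of an invariant fibration of $V\times V$.

If $\overline W$ were generically finite over its image in $Y\times Y$, it would be bounded. Then $M\boxplus M=\N^{2r}(L\boxplus L)$ would vanish on it, contrary to our assumption. So the induced fibration on the fiber $F_1\times F_2$ of $V\times V\to Y\times Y$ has fibers of positive dimension. By Lemma~\ref{lem:exceptional}(3) they contain, say, the varieties $F_1\times\{x\}$.

\smallskip
{\sl Step 3.-- Conclusion.} Take $x$ generic. Over $F_1\times\{x\}$, the torsor $Z^0$ is fibered by rational multisections. They are the $\mathbb G$-translates of one of them, and $f$ permutes them. Their common stabilizer in $\mathbb G$ is finite; let $e$ be its order. Taking $e$-th powers, we get rational sections $\varphi_i$ of $L_i^{\otimes e}$ on $F_1$, such that $f^*\varphi_i$ is a constant multiple of $\varphi_i\varphi_{i+1}$ (with $\varphi_{\rho+1}=1$). Their divisors satisfy $f^*D_i-D_i=D_{i+1}$.

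Thus the divisor $(f^n)^*D_1$ is a polynomial in $n$. Its multiplicities are bounded, because $f$ is an automorphism. So it is constant, and $D_2=0$. This means that $M$ vanishes on $F$, and contradicts $r(F)=r$.
\end{proof}

\section{Proof of Theorem~\ref{thm:structure}}

\subsection{Reduction}
By Lemma~\ref{lem:albanese}, we only have to show that the fiber $F'$ of $p\colon X\to A$ is bounded. We argue by induction on $k=\dim X$, and we may replace $X$ by any cover. We may assume $\dim F'>0$.

Among the invariant fibrations of covers of $X$ whose fibers have positive dimension and are contracted by $p$, choose one with fibers of least dimension. We get morphisms
\[
X\xrightarrow{\ \pi\ }Y\longrightarrow A,
\]
where the fiber $F$ of $\pi$ is primitive and $q(F)=0$. The manifold $Y$ is maximal, has no first integral, and its Albanese variety is $A$. By induction, the fiber of $Y\to A$ is bounded. If $F$ is bounded, Lemma~\ref{lem:vertical}(2) concludes the proof. So we assume that $F$ is exceptional, and look for a contradiction. Set $d=\dim F$ and $t=2k+1$.

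\begin{lem}\label{lem:transverse}
No invariant fibration of a cover of $X$, with fibers of positive dimension, is generically finite on the preimage of $F$.
\end{lem}

\begin{proof}
Let $X_1$ be the base of such a fibration. Passing to covers, we may assume that $X_1$ is maximal. By induction, its Albanese fiber is bounded. Since $F$ is contracted in $A$, a cover of $F$ maps to this fiber, generically finitely onto its image. So this cover has a big invariant class, and $F$ is bounded.
\end{proof}

We always take an iterate of $f$ which is unipotent on $\Pic(X)$, and $L$ denotes an ample line bundle on $X$. So the assumption made on $L$ in Section~\ref{sec:wronskian} holds on all fibers. By Lemma~\ref{lem:gap} and primitivity, a $C$-adapted class on $F$ satisfies $\alpha^d\leq C'\ee(\alpha)^d$. Proposition~\ref{pro:wronskian} then gives
\begin{equation}\label{eq:F}
\ee(\alpha)\geq c(C)>0\quad\text{for every $C$-adapted class $\alpha$ on $F$.}
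\end{equation}

\subsection{The growth on $F$ is quadratic}
Let $r=r(F)$, and suppose that $r\geq 2$. We work on $F$, with $M=\N^{2r}L$ and $M'=\N^{2r-1}L$. The class $P=K_F+tM$ is pseudo-effective by Lemma~\ref{lem:mmp}. It is not big, since it is invariant. Take integers $\ell\geq 1$ and $s\geq\ell^2$; in this paragraph, the constants $C$ do not depend on them. Set
\[
H=\ell^{2-2r}\sum_{i=0}^{2r}L(i\ell).
\]
Let $\beta$ be the nef class given by $P+H/s$ on the minimal model of Lemma~\ref{lem:mmp}, and let $\alpha=\beta+sM$. We view them on a common resolution. By the negativity lemma, every nef class $\leq P+H/s+sM$, on any model, is $\leq\alpha$.

Since $f^*H\leq CH$, this gives property (a). Property (b) is read on the minimal model, where $K\leq\alpha$. By Lagrange interpolation, $CH\pm\ell^{j+2-2r}\N^jL$ is nef. Expanding the nef classes $L(\pm s)/s^{2r-1}$, we deduce that $C(H/s+sM)\pm M'$ is nef. As $H/s+sM\leq\alpha$, we get (c). So a small ample perturbation of $\alpha$ is $C$-adapted.

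Let us bound $\alpha^d=\sum_a\binom da s^aM^a\cdot\beta^{d-a}$. The term $\beta^d$ is the volume of $P+H/s$, which tends to $0$ as $s\to\infty$. For $a\geq 1$, consider the polynomial
\[
j\mapsto L(j)^a\cdot\beta^{d-a}=L^a\cdot((f^{-j})^*\beta)^{d-a}.
\]
Its degree is at most $2ra$, and the coefficient of $j^{2ra}$ is $M^a\cdot\beta^{d-a}/(2r)!^a$. For $0\leq j\leq (s\ell^{2r-2})^{1/2r}$ we have
\[
(f^{-j})^*\beta\leq P+(f^{-j})^*H/s\leq CL,
\]
so the polynomial is bounded at these integers. Hence $s^aM^a\cdot\beta^{d-a}\leq C\ell^{(2-2r)a}$. Taking first $\ell$ and then $s$ large, we make $\alpha^d$ arbitrarily small. This contradicts \eqref{eq:F}. Therefore $r(F)=1$.

By Lemma~\ref{lem:vertical}(1), $\N^4L$ lies in $\pi^*\N(\NS(Y))$, so it vanishes on $F'$. Thus $r(F')=1$. The same lemma, applied to the smooth morphism $p$, gives
\begin{equation}\label{eq:N3}
\N^3L\in p^*\NS(A).
\end{equation}

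\subsection{An intermediate fibration}
Let $u$ be the linear part of $f$ on $A$. We define a non-zero abelian subvariety $G\subset A$ on which $u=\Id$, and equivariant morphisms $Y\to T\to A/G$. We also define a line bundle $H$ on $Y$ whose class is invariant, which is very ample on the fibers over $A$, and nef on the generic fiber over $A/G$.

If $u=\Id$, then $Y$ is bounded. We take $G=A$, $T$ a point, and $H$ very ample.

Assume that $u\neq\Id$. Let $G_0\neq 0$ be the neutral component of $\ker(u-\Id)\cap(u-\Id)A$. Consider the invariant fibrations of covers of $Y$ whose fibers are mapped non-trivially into cosets of $G_0$. Choose one with fibers of least dimension. After a base change, it is a morphism $Y\to T$. Let $Y_y$ be the fiber through $y$, and denote the map $Y\to A$ by $p$ too. The subvariety $p(Y_y)-p(y)$ of $G_0$ is an invariant function of $y$, so it is a constant $G$. Then $G-g=G$ for general $g\in G$, so $G$ is an abelian subvariety, and $T$ maps to $A/G$.

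The manifold $A_T=A\times_{A/G}T$ is a $G$-torsor over $T$, and the action of $G$ commutes with $f$. Since $X$ surjects onto it, $H_1(A_T;\Q)=H_1(A;\Q)$. So every $c_1\in H_1(G;\Q)$ is of the form $\N c$ with $c\in H_1(A_T;\Q)$. For $c_2,\dots,c_j\in H_1(G;\Q)$, the Pontryagin product $c_1*\dots*c_j$ is then $\N(c*c_2*\dots*c_j)$. Hence
\begin{equation}\label{eq:image}
\text{the image of $H_j(G;\Q)$ in $H_j(A_T;\Q)$ lies in the image of $\N$, for $j>0$.}
\end{equation}
In particular, invariant cohomology classes of $A$ of positive degree vanish on $G$.

By Lemma~\ref{lem:vertical}(2), there is a line bundle $H$ on $Y$ which is ample over $A$ and has an invariant class. After taking a multiple, $H$ is very ample over $A$, the sheaf $\mathcal E=p_*H$ is locally free, and $f^*\mathcal E\simeq\mathcal E\otimes\xi$ with $\xi\in\Pic^0(A)$. The Chern classes of $\mathcal E$ are invariant. So is the first Chern class of its maximal destabilizing subsheaf relative to $A\to A/G$. Therefore, on a general coset of $G$, the bundle $\mathcal E$ is semistable with zero Chern classes. Such a bundle is an extension of unitary flat bundles \cite[Theorem~2]{Sim}, hence nef. So $H$ has the required properties.

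\subsection{The polarizations}\label{par:polarizations}
Let $V$ be the fiber of $X\to T$, and $Y_T$ that of $Y\to T$. The system $Y_T$ is bounded, since $H$ and $p^*\NS(A)$ are invariant on it. Set $M=\N^2L$; we may assume that it is a line bundle. If $\Gamma$ is a curve contracted in $A/G$, then $\N^4L\cdot\Gamma=0$ by \eqref{eq:N3}. As $L(j)\cdot\Gamma>0$ for all $j$, we get
\begin{equation}\label{eq:curves}
\N^3L\cdot\Gamma=0\quad\text{and}\quad M\cdot\Gamma\geq 0 .
\end{equation}
So $r(V)=1$. Moreover $M$ is generically positive on $V$; otherwise its nef reduction would contradict Lemma~\ref{lem:transverse}. By Lemma~\ref{lem:mmp}, $K_V+tM$ is pseudo-effective.

For an integer $s\geq 1$, apply Lemma~\ref{lem:mmp} to $K_X+tM+L/s$ over $Y$.

{\sl Each step of this program is equivariant.} Suppose that $f$ acts on the current model, and take an equivariant common resolution with $X$. It carries an ample class $\widetilde L=L-E$, with $E$ exceptional and fixed by $f$. Lift a curve of the next ray to a curve $\Gamma$ in the resolution. By \eqref{eq:curves} and $M\cdot\Gamma=0$, the positive polynomial $\widetilde L(j)\cdot\Gamma$ has degree $\leq 1$, so it is constant. The curve has therefore a bounded orbit in homology. As $f$ is unipotent, it fixes the ray, and it acts on the next model.

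Let $X_s$ be an equivariant common resolution of $X$ and the minimal model. Let $\beta_s\leq K_X+tM+L/s$ be the class pulled back from the minimal model, and set
\[
\alpha_s=\beta_s+sM+tH=\Theta_s+(s+t)M+L/s .
\]
Here $\Theta_s$ is $K_X+tH$ minus an exceptional divisor. This divisor depends linearly and equivariantly on $K_X+tM+L/s$, and $f^*$ is unipotent on $\NS(X)$ and of finite order on exceptional divisors. So $f^*\Theta_s=\Theta_s$.

On the generic fiber over $A/G$, the class $\beta_s+2kH$ is nef. Indeed, by the cone theorem and \cite{Kaw}, it suffices to test it on rational curves $\Gamma$ with $\beta_s\cdot\Gamma\geq-2k$. These are contracted in $A$. Either they are contracted in $Y$, and $\beta_s\cdot\Gamma\geq 0$, or $H\cdot\Gamma\geq 1$.

On the same fiber, $(f^j)^*\alpha_s=\alpha_s+(j\N L+j^2M/2)/s$ is nef for all $j$. It follows that
\begin{equation}\label{eq:distortion}
2\alpha_s\pm\N L\quad\text{and}\quad 3\alpha_s-(f^j)^*\alpha_s\ \ (|j|\leq s)\quad\text{are nef.}
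\end{equation}
We add to $\alpha_s$ a very small multiple of $\widetilde L/s+sM$, without changing notation. This makes it ample on that fiber and preserves \eqref{eq:distortion}. Property (b) is again read on the minimal model. So $\alpha_s$ is $C$-adapted on $F$ and on $V$, with $C$ independent of $s$. By \eqref{eq:F}, and since $\alpha_s-H$ is nef, there is $c>0$ such that
\begin{equation}\label{eq:seshadri}
\ee(\alpha_s|_{F'})\geq c,\qquad\text{and}\qquad \ee(\alpha_s)\geq c\ \text{ on $X_s$ if } u=\Id .
\end{equation}

We now compute volumes. Let $U$ be the vector space with basis $L$, $\N L$, $M$, on which we set $\N M=0$. It is the irreducible representation of dimension $3$ of $\mathfrak{sl}_2$, with $\N$ as raising operator. The $\mathfrak{sl}_2$-invariants of $\Sym^\bullet U$ are the polynomials in
\[
Q=(\N L)^2-2LM .
\]
The monomial $M^aL^b$ has weight $2(a-b)$. So it lies in the image of $\N$ if $a>b$, and it is a multiple of $Q^a$ modulo this image if $a=b$.

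Let $W$ be $V$ or $F'$, and $w=\dim W$. The numbers $M^aL^b\Theta_s^{w-a-b}\cdot W$ are bounded, because $\alpha_s-sM$, $M$ and $L$ are nef and $\leq CL$ on $W$. Expanding $\alpha_s^w$, we find
\begin{equation}\label{eq:volume}
\alpha_s^w\cdot W=\sum_a c_{a,w}\,Q^a\,\Theta_s^{w-2a}\cdot W+O(1/s)=O(1),
\end{equation}
with universal constants $c_{a,w}$.

\subsection{The case $u\neq\Id$}

{\sl Step 1.-- An invariant lift of $Q$.} By \eqref{eq:seshadri} and \eqref{eq:volume}, there are $a$ and a power $\Theta$ of some $\Theta_s$ such that $Q^a\,\Theta\cdot F'\neq 0$. Let $\phi$ be the $\N$-invariant linear form on $\Sym^{2a}U$ given by intersection with $\Theta\cdot F'$. View $U$ in $\NS(F')$. The kernel of the restriction $\NS(X)\to\NS(F')$ is $p^*\NS(A)$. To a linear lift $\iota\colon U\to\NS(X)$, associate
\[
c_\iota\colon U\to\NS(A),\qquad c_\iota(x)=p_*\big(\Theta\,\iota(Q)^a\,\iota(x)\big).
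\]
If we add $p^*h$ to $\iota$, with $h\colon U\to\NS(A)$, the projection formula shows that $c_\iota$ changes by $h\circ\Lambda$. Here, for a basis $(e_i)$ of $U$,
\[
\Lambda(x)=\sum_i\phi\Big(\frac{\partial(Q^ax)}{\partial e_i}\Big)e_i .
\]
The endomorphism $\Lambda$ commutes with $\N$, so it has a single eigenvalue. By Euler's formula its trace is $(2a+3)\phi(Q^a)\neq 0$, so it is invertible. Hence exactly one lift satisfies $c_\iota=0$. By uniqueness it commutes with $f^*$, and $Q'=\iota(Q)$ is an invariant cohomology class on $X$.

\smallskip
{\sl Step 2.-- The volume of $V$ is small.} Write $L=\iota(L)+p^*h$ and $v=\dim V$. On $V$ the class $p^*h$ is invariant, so $Q-Q'=-2\N(p^*h\cdot\N L)$. Thus $Q^a\Theta_s^{v-2a}\cdot V=Q'^a\Theta_s^{v-2a}\cdot V$ for all $a$. The class of $V$ in $X_s$ is the pull-back of the class of a fiber of $A_T\to T$, so it lies in the image of $\N$ by \eqref{eq:image}. As $Q'$ and $\Theta_s$ are invariant on $X_s$, all these numbers vanish. By \eqref{eq:volume}, $\alpha_s^v\cdot V\to 0$. In particular $\ee(\alpha_s|_V)\to 0$.

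\smallskip
{\sl Step 3.-- Conclusion.} Lemma~\ref{lem:gap} gives an invariant fibration of $V$, with fibers $W$ of dimension $w>0$ such that $\alpha_s^w\cdot W\leq(C\,\ee(\alpha_s|_V))^w$. By Lemma~\ref{lem:transverse} and the primitivity of $F$, it comes from an invariant fibration of $Y_T$. By the choice of $T$, either $W=V$, or $W$ is contracted by $p$. For large $s$, the second case is excluded by \eqref{eq:seshadri}. So $\alpha_s^v\cdot V\leq (C\,\ee(\alpha_s|_V))^v$, and Proposition~\ref{pro:wronskian} contradicts Step~2.

\subsection{The case $u=\Id$}\label{par:translation}
Here we use the graphs of the iterates of $f$. Fix a large integer $n$, take $s=2kn$, and write $X$ and $\alpha$ for $X_s$ and $\alpha_s$. All constants below are independent of $n$. We know that $\alpha^k\leq C$ and $\ee(\alpha)\geq c$. The degrees of $K_X$ and $H$ are at most $C$, and so is $\mu_{\max}(T_X)$ by Lemma~\ref{lem:slopes}(1).

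Since $Y$ is bounded, we may assume that $f$ acts on it by an element of $\Aut(Y)^0$ \cite{Lie}, which generates a dense subgroup of a connected commutative algebraic group $\mathbb H$. As there is no first integral, $\mathbb H$ has an open orbit $Y^0\simeq\mathbb H$. All orbits of $f$ in $Y^0$ are dense, so $\pi$ is smooth on $X^0=\pi^{-1}(Y^0)$. Let
\[
\psi\colon X^0\times X^0\to\mathbb H,\qquad \psi(x,x')=\pi(x')-\pi(x),\qquad\text{and}\qquad g=f\times f .
\]
By Lemma~\ref{lem:exceptional}(1), the first integrals of $g$ come from $Y\times Y$, hence they factor through $\psi$. Let $W$ be the closure of a very general fiber of $\psi$; its dimension is $w=k+d$. By \cite{AC}, the very general orbits of $g$ in $W$ are dense. Moreover $W$ is a component of the preimage of the graph of an element of $\mathbb H$, and this graph is cut out by sections of a fixed multiple of $H\boxplus H$. So the degree of $W$ for $\alpha\boxplus\alpha$ is bounded. By \eqref{eq:distortion}, Lemma~\ref{lem:orbit} applies both to $(X,f)$ and to $(W,g)$.

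\smallskip
{\sl Step 1.-- A determinant.} Let $\tau$ be a rational number close to $c_1n^{-1/w}$, with a small constant $c_1$, and let $J=n\binom{m\tau+w}{w}\geq cm^w$. By Lemma~\ref{lem:orbit}, there are sections $\varphi_1,\dots,\varphi_J$ of $m(\alpha\boxplus\alpha)$ on $X\times X$ whose jets of order $m\tau$ along $W$, at $n$ consecutive points of a very general orbit, are independent.

Let $\mathcal F$ be the foliation defined by $\psi$. Take the jets of order $m\tau$ along $\mathcal F$ of the sections $\varphi_i\circ g^j$, for $0\leq j<n$. Their determinant is a non-zero section $\Delta$, on $X\times X$, of
\[
\frac{Jm}{n}\sum_{j<n}(g^j)^*(\alpha\boxplus\alpha)+\frac{Jm\tau}{w+1}K_{\mathcal F}.
\]
The foliation is defined by the pull-back of a fixed rational form on $Y\times Y$, so $K_{\mathcal F}\leq(K_X+CH)\boxplus(K_X+CH)$. Hence the divisor of $\Delta$ on a very general $\{x\}\times X$ has degree $\leq CJm$.

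\smallskip
{\sl Step 2.-- For $0\leq l<n$, $\Delta$ has multiplicity $\geq cJm$ along the graph $\Gamma$ of $f^l$.} Let $\theta$ be in the Lie algebra of $\mathbb H$, viewed as a vector field on $Y$. Consider the manifold
\[
W_\theta=\{(x,x',z)\in X^0\times X^0\times\C\ ;\ \pi(x')=\exp(z\theta)\,\pi(f^l(x))\}.
\]
It contains a dense open subset of $\Gamma\times\{0\}$, and the level sets of $z$ are fibers of $\psi$. Since $\theta$ is arbitrary, it suffices to bound from below the order of $\Delta$ along $\Gamma$ inside $W_\theta$.

Let $\mathcal T\subset T_X\oplus\mathcal O_X$ be the sheaf of pairs $(\xi,h)$ with $d\pi(\xi)=h\theta$. It has rank $d+1$, and its degree is at least that of $\pi^*K_Y-K_X$, hence $\geq -C$. As $\mu_{\max}(\mathcal T)\leq C$, we get $\mu_{\max}(\mathcal T^*)\leq C$.

A local section of $\mathcal T$ gives a regular vector field $\xi(x')+h(x')\partial_z$ on an open subset of $X\times X\times\C$. These fields are tangent to $W_\theta$, and span the normal bundle of $\Gamma$ in $W_\theta$. Suppose that $\sum_i P_i(z)\varphi_i$, with $P_i\in\C[z]$, has order $b$ along $\Gamma$ in $W_\theta$. Differentiating it $b$ times along these fields, we get a non-zero section of
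\[
(\Sym^b\mathcal T)^*\otimes\mathcal O\big(m\alpha+m(f^{-l})^*\alpha\big)
\]
on the whole of $\Gamma\simeq X$. By Lemma~\ref{lem:slopes}(2), for $S\leq 1$, the tuples $(P_i)$ for which the order is at least $mS$ form a submodule of $\C[z]^J$ of codimension
\[
e\leq C(mS)^{d+1}m^k\leq C_1S^{d+1}Jm .
\]
This submodule contains $z^{mS}\C[z]^J$, so it has a basis with determinant $z^e$. Computing in this basis, and using that $g$ preserves $\Gamma$ and $W_\theta$, we see that $z^e\Delta$ has order at least $Jm(S-\tau)$ along $\Gamma$. So $\Delta$ has order at least $Jm(S-\tau-C_1S^{d+1})$. Since $d\geq 1$, the claim follows by fixing $S$ small and taking $n$ large.

\smallskip
{\sl Step 3.-- Conclusion.} On $\{x\}\times X$ we have a divisor of degree $\leq CJm$, with multiplicity $\geq cJm$ at the $n$ points $f^l(x)$. Lemma~\ref{lem:orbit}, applied to $X$, gives
\[
n\cdot cJm\cdot(cn^{-1/k})^{k-1}\leq CJm .
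\]
This is false for large $n$, and Theorem~\ref{thm:structure} is proved. \qed

\medskip
\begin{center}
{\bf Part III.-- The lower bound}
\end{center}

\section{Proof of Theorem B and Corollary C}

We may assume $\dd(f)>0$. We shall find $cn^{\dd(f)}$ orbits that are pairwise $\varepsilon$-apart at least $2n/3$ times. By uniform continuity, it is enough to do this for an iterate of $f$.

\subsection{Reduction to a family of abelian varieties}
For a class $L$, set $\overline L_n=\frac1{2n+1}\sum_{|j|\leq n}L(j)$. If $L$ is ample, then $C\overline L_n-L$ is nef for some $C$ independent of $n$. Indeed, for every curve $\Gamma$, the value at $0$ of the positive polynomial $L(j)\cdot\Gamma$ is at most a constant times its average.

For an invariant irreducible subvariety $S$, let $\dd(S)$ be the degree in $n$ of $\overline L_n^{\,\dim S}\cdot S$. This number does not depend on the ample class or on the iterate, and it does not change under covers \cite[\S 2.1]{LOZ}. We have $\dd(X)=\dd(f)$.

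Choose an invariant irreducible $S\subset X$ of least dimension such that $\dd(S)\geq\dd(f)$. The functions on $S$ that are fixed by some iterate form a fibration. Its fiber, once resolved, has no first integral, and an iterate of $f$ acts on it linearly over a field isomorphic to $\C$. A maximal cover of this fiber is defined by a finite extension of $\C(S)$. Enlarging it, we may assume that this extension is Galois, that $f$ commutes with its Galois group $\Pi$, and that the generic fiber has a rational point. We obtain equivariant morphisms
\[
\nu\colon X'\to S\qquad\text{and}\qquad X'\xrightarrow{\ \pi\ }Y\longrightarrow B,
\]
where $X'$, $Y$ and $B$ are smooth, $\nu$ is generically finite, $f$ acts trivially on $B$, and $\pi$ is a model of the Albanese map of the generic fiber of $X'\to B$. Over an open set $B^0\subset B$, this Albanese variety extends to an abelian scheme $\mathcal A\to B^0$, with a birational morphism $Y|_{B^0}\to\mathcal A$.

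\begin{lem}\label{lem:minimal}
We have $\dd(f)\leq\dd(X')\leq\dd(Y)$, and no proper invariant subvariety of $X'$ dominates $B$.
\end{lem}

\begin{proof}
Let $L'$ and $H$ be ample on $X'$ and $Y$, and let $e=\dim Y$. By Theorem~\ref{thm:structure} and Lemma~\ref{lem:vertical}(2), $L'=L_0+\pi^*\zeta$ with $\N^2L_0=0$. The average being symmetric,
\[
\overline{L'}_n=L_0+\pi^*\overline\zeta_n\leq C(L'+\pi^*\overline H_n).
\]
So the volume of $\overline{L'}_n$ is at most $C\sum_i\overline H_n^{\,i}\cdot H^{e-i}\leq C'\,\overline H_n^{\,e}$. This proves the first assertion.

Let $S'\subsetneq X'$ be invariant and irreducible. The map $\nu$ is composed of a finite map, blow-ups with invariant centers, and birational morphisms of manifolds. So $X'$ has an ample class of the form $\nu^*L-E$, with $E$ invariant. Its average is $\nu^*\overline L_n-E$. Therefore $n^{\dd(S')}$ is bounded by a fixed combination of numbers $\overline L_n^{\,i}\cdot R$, where the $R$ are fixed $i$-dimensional subvarieties of $\nu(S')$. Each $R$ is a component of a complete intersection of multiples of $L$ in $\nu(S')$. Since $C\overline L_n-L$ is nef, we get $\dd(S')\leq\dd(\nu(S'))<\dd(f)$.

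If $S'$ dominated $B$, it would dominate $Y$ by Lemma~\ref{lem:albanese}(1). Its volume for $\overline{L'}_n+\pi^*\overline H_n$ would then be at least $\overline H_n^{\,e}$, so that $\dd(S')\geq\dd(Y)\geq\dd(f)$. This is a contradiction.
\end{proof}

Thanks to this lemma, we can shrink $B^0$ so that $Y|_{B^0}=\mathcal A$, and so that $X'|_{B^0}$ lies over the open subset of $S$ where $\nu$ is an \'etale Galois covering. We also take $B^0$ closed in an affine space.

On $\mathcal A$ we have $f(y)=u(y)+\sigma$, where $u$ is unipotent and $\sigma$ is a section. Hence
\begin{equation}\label{eq:binomial}
f^j=\sum_{i\geq 0}\binom ji a_i,\qquad a_0=\Id,\qquad a_i=(u-\Id)^{i-1}\circ(f-\Id).
\end{equation}
Over a ball of $B^0$, the family $\mathcal A$ is real analytically the product of the ball and a real torus $\mathbb T$. The projection $\phi$ to $\mathbb T$ is the {\bf Betti map}; it is a group isomorphism on each fiber. Let $\rho_i$ be the generic real rank of $\phi_i=\phi\circ a_i$. For $i\geq 1$ we have $\phi_{i+1}=(u-\Id)\phi_i$. Set $\rho=\sum_{i\geq 1}\rho_i$.

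\subsection{Volumes}

\begin{lem}\label{lem:betti}
We have $\dd(Y)\leq\rho$.
\end{lem}

\begin{proof}
The function $\psi=1+\log(1+|b|^2)$ on $B^0$ gives a plurisubharmonic exhaustion of $\mathcal A$. If $\omega$ and $\omega+dd^cg$ are smooth closed semipositive forms on $\mathcal A$, and $g\leq C\psi$, then
\begin{equation}\label{eq:comparison}
\int_{\mathcal A}(\omega+dd^cg)^e\leq\int_{\mathcal A}(\omega+(C+1)dd^c\psi)^e .
\end{equation}
This follows from Stokes' formula applied to $\max(g,(C+1)\psi-R)$, when $R\to\infty$.

Let $\kappa_Y$ be the Fubini--Study form of a very ample line bundle $H$ on $Y$. The form $\kappa'=\kappa_Y+[-1]^*\kappa_Y$ is the curvature of a metric on the symmetric line bundle $H'=H\otimes[-1]^*H$ over $\mathcal A$. Shrinking $B^0$, we have $[2]^*H'\simeq H'^{\otimes 4}$. This isomorphism is an isometry for the canonical metric of $H'$. The curvature of the canonical metric is the Betti form $\theta$: it is semipositive, and it is locally the pull-back by $\phi$ of a constant symplectic form on $\mathbb T$ (see \cite[\S 2]{CGHX}).

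Write $\kappa'=\theta+dd^cg$, where $g$ is the logarithm of the ratio of the two metrics. The function $g\circ[2]-4g$ is the logarithm of a positive continuous semi-algebraic function, so it is $O(\psi)$ by the \L ojasiewicz inequality. Taking maxima on the fibers, we get $|g|\leq C\psi$. As $\psi\circ f=\psi$, the same bound holds for all the functions $g\circ f^j$.

By \eqref{eq:binomial} and the Cauchy--Schwarz inequality, $(f^j)^*\theta\leq C\sum_in^{2i}a_i^*\theta$ for $|j|\leq n$. So \eqref{eq:comparison} gives
\[
\overline H_n^{\,e}\leq C\int_{\mathcal A}\Big(dd^c\psi+\sum_{i\geq 0}n^{2i}a_i^*\theta\Big)^e .
\]
This integral is finite. Indeed, \eqref{eq:comparison} allows us to replace the forms $a_i^*\theta$ by the forms $a_i^*\kappa'$, which are sums of pull-backs of Fubini--Study forms by algebraic maps.

Now expand the integrand. For $j\geq i\geq 1$, the form $a_j^*\theta$ is a pull-back by $\phi_i$. So a non-zero term has at most $\rho_i/2$ factors of index $\geq i$, for every $i\geq 1$. Its degree in $n$ is therefore at most $\rho$.
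\end{proof}

\subsection{Orbits}
Choose a point of $\mathcal A$ at which every $\phi_i$ has rank $\rho_i$. By the constant rank theorem, there are real coordinates $y_1,\dots,y_{2e}$ on a small cube around it such that, for $i\geq 1$, the map $\phi_i$ is a bi-Lipschitz function of $(y_1,\dots,y_{\rho_i})$. In this cube, take a grid with mesh $n^{-i}$ in the coordinates $y_l$ with $\rho_{i+1}<l\leq\rho_i$, the other coordinates being fixed. Lift each point to $X'$. We get a set $\mathcal G_n$ with at least $cn^\rho$ elements. It lies in a fixed compact invariant set, namely the preimage of a small closed ball of $B^0$.

Say that $x$ and $x'$ in $\mathcal G_n$ are {\bf close} if $dist(f^j\nu(x),f^j\nu(x'))\leq\varepsilon$ for at least $n/3$ of the times $0\leq j<n$. Take $\varepsilon$ small. By compactness, if $x$ and $x'$ are close, there is $\gamma\in\Pi$ such that $f^j(x)$ is very near $f^j(\gamma x')$ for at least $n/(3|\Pi|)$ times. In particular $\gamma x'$ lies in the domain of $\phi$. At these times, each coordinate of the polynomial sequence
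\[
j\mapsto\sum_i\binom ji\big(\phi_i(\pi(x))-\phi_i(\pi(\gamma x'))\big)\in\mathbb T
\]
is within $1/(20|\Pi|)$ of $0$ in $\R/\Z$. So no coordinate is $\eta$-equidistributed on $\{0,\dots,n-1\}$, for some $\eta>0$ depending only on $|\Pi|$.

We use Weyl's inequality in the form of \cite[Proposition~4.3]{GT}: if $\sum_i\binom ji\lambda_i$ is not $\eta$-equidistributed modulo $1$, there is a positive integer $h$, bounded in terms of $\eta$ and the degree, such that $\|h\lambda_i\|_{\R/\Z}\leq Cn^{-i}$ for all $i\geq 1$.

Thus, once $x'$ is given, $\phi_i(\pi(x))$ lies in a bounded number of balls of radius $Cn^{-i}$, for every $i\geq 1$. So $x'$ is close to a bounded number of points of $\mathcal G_n$. A maximal subset of $\mathcal G_n$ without close pairs has then at least $c'n^\rho$ elements. Their images in $X$ are pairwise $\varepsilon$-apart at least $2n/3$ times. Since $\rho\geq\dd(f)$ by Lemmas~\ref{lem:minimal} and~\ref{lem:betti}, Theorem~B is proved. \qed

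\subsection{Proof of Corollary C}
If the mean distance between two orbits of length $n$ exceeds $2\varepsilon$, they are $\varepsilon$-apart at least $\varepsilon n/\mathrm{diam}(X)$ times. So Theorem~A gives $\hmean(f)\leq\dd(f)$. The bounds on $\dd(f)$ are those of \cite{CPR} and \eqref{eq:HJ}.

Let $X$ be projective. Theorem~B gives $\hmean(f)\geq\dd(f)$, and \eqref{eq:CPR} completes the estimate of $\hpol(f)$. If $\hpol(f)<2$, then $s_1(f)=0$ by \eqref{eq:HJ}, because $s_1(f)$ is even. So an iterate of $f$ lies in $\Aut(X)^0$ \cite{Lie}, and $f^*$ has finite order. An element of $\Aut(X)^0$ with polynomial entropy $<1$ lies in a compact subgroup, by the proposition of \cite[\S 8.2]{CPR}; then $f$ does too. Conversely, an element of a compact subgroup is an isometry for some metric, so its polynomial entropy is zero. \qed

\begin{thebibliography}{99}

\bibitem{AC} E.~Amerik and F.~Campana, \emph{Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial}, Pure Appl. Math. Q. 4 (2008).

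\bibitem{BCE} T.~Bauer, F.~Campana, T.~Eckl, S.~Kebekus, T.~Peternell, S.~Rams, T.~Szemberg and L.~Wotzlaw, \emph{A reduction map for nef line bundles}, in Complex geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem{CGHX} S.~Cantat, Z.~Gao, P.~Habegger and J.~Xie, \emph{The geometric Bogomolov conjecture}, Duke Math. J. 170 (2021).

\bibitem{CPR} S.~Cantat and O.~Paris-Romaskevich, \emph{Automorphisms of compact K\"ahler manifolds with slow dynamics}, Trans. Amer. Math. Soc. 374 (2021), 1351--1389. We follow the numbering of arXiv:2002.03615.

\bibitem{Del} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{Dem} J.-P.~Demailly, \emph{Monge--Amp\`ere operators, Lelong numbers and intersection theory}, in Complex analysis and geometry, Plenum, 1993.

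\bibitem{ELK} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem{Giz} M.~Gizatullin, \emph{Rational $G$-surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).

\bibitem{GT} B.~Green and T.~Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).

\bibitem{Gromov} M.~Gromov, \emph{On the entropy of holomorphic maps}, Enseign. Math. 49 (2003).

\bibitem{Hu} F.~Hu, \emph{Degree growth of rational and meromorphic self-maps}, arXiv:2610.18094.

\bibitem{HJ1} F.~Hu and C.~Jiang, \emph{An upper bound for polynomial volume growth of automorphisms of zero entropy}, arXiv:2408.15804.

\bibitem{HJ2} F.~Hu and C.~Jiang, \emph{A lower bound for polynomial volume growth of automorphisms of zero entropy}, arXiv:2604.21398.

\bibitem{HJ3} F.~Hu and C.~Jiang, \emph{Uniform Tur\'an estimates and sharp bounds for degree and mixed orbit growth}, arXiv:2609.29877.

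\bibitem{HK} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003).

\bibitem{KT} A.~Katok and J.-P.~Thouvenot, \emph{Slow entropy type invariants and smooth realization of commuting measure-preserving transformations}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).

\bibitem{Kaw} Y.~Kawamata, \emph{On the length of an extremal rational curve}, Invent. Math. 105 (1991).

\bibitem{Kol} J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Princeton University Press, 2007.

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Lie} D.~Lieberman, \emph{Compactness of the Chow scheme: applications to automorphisms and deformations of K\"ahler manifolds}, Lecture Notes in Math. 670, Springer, 1978.

\bibitem{LOZ} H.-Y.~Lin, K.~Oguiso and D.-Q.~Zhang, \emph{Polynomial log-volume growth and the GK-dimensions of twisted homogeneous coordinate rings}, J. Noncommut. Geom. 19 (2025), 451--493.

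\bibitem{NN} M.~S.~Narasimhan and M.~V.~Nori, \emph{Polarisations on an abelian variety}, Proc. Indian Acad. Sci. Math. Sci. 90 (1981).

\bibitem{Phi} P.~Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986).

\bibitem{RRZ} Z.~Reichstein, D.~Rogalski and J.~J.~Zhang, \emph{Projectively simple rings}, Adv. Math. 203 (2006).

\bibitem{SB} N.~Shepherd-Barron, \emph{Miyaoka's theorems on the generic seminegativity of $T_X$ and on the Kodaira dimension of minimal regular threefolds}, Ast\'erisque 211 (1992).

\bibitem{Sim} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem{Yomdin} Y.~Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
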